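\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\Z{{\mathbb Z}} \def\N{{\mathbb N}} \def\Q{{\mathbb Q}} \def\F{{\mathbb F}}
\def\CC{{\mathcal C}} \def\MM{{\mathcal M}} \def\TT{{\mathcal T}}
\def\GG{{\mathcal G}} \def\BB{{\mathcal B}}
\def\Aut{{\rm Aut}} \def\Out{{\rm Out}} \def\Inn{{\rm Inn}}
\def\Fix{{\rm Fix}} \def\ind{{\rm ind}} \def\hp{\hat\pi}
\def\cl#1{\overline{\langle #1\rangle}}

\begin{document}

\title{\bf Conjugacy $p$-separability and conjugacy separability of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $S$ be an oriented surface of finite type, and let $\TT_q(S)$ be the group of mapping classes
that act trivially on $H_1(S,\Z/q)$. Paris proved that $\TT_p(S)$ is residually $p$ for every prime
$p$. We prove that it is conjugacy $p$-separable, with no restriction on $S$ or on $p$. The same
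argument shows that the whole mapping class group, all the groups $\TT_q(S)$, and the braid groups
are conjugacy separable. The main technical result is that an element of the pro-$p$ congruence
completion which conjugates a pseudo-Anosov class $f$ to a mapping class is itself a mapping class,
up to a limit of powers of $f$.
\end{abstract}

\section{Introduction}

A group is {\it conjugacy separable} if any two non-conjugate elements have non-conjugate images in
some finite quotient. It is {\it conjugacy $p$-separable} if the quotient can always be chosen to be
a $p$-group. When one of the two elements is required to be trivial, these definitions become those
of a {\it residually finite} group and of a {\it residually $p$} group.

Let $S$ be a closed connected oriented surface with finitely many points (possibly none) removed. We
assume $\chi(S)<0$. Let $\MM(S)$ be its mapping class group, whose elements may permute the
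punctures. For $q\ge1$, let $\TT_q(S)$ be the kernel of the action of $\MM(S)$ on $H_1(S,\Z/q)$. So
$\TT_1(S)=\MM(S)$. The torus needs no separate treatment, since it has the same groups as the
once-punctured torus. Grossman \cite{Gro} showed that $\MM(S)$ is residually finite, and Paris
obtained the following.

{\bf Theorem 1.1} (Paris \cite{Par}). {\it For every prime $p$, the group $\TT_p(S)$ is residually
$p$, and $\pi_1(S)$ is conjugacy $p$-separable.}

Conjugacy $p$-separability has since been proved for other groups, such as right-angled Artin groups
\cite{Toi} and some Fuchsian and graph manifold groups \cite{Wil}. For mapping class groups, the known
results concern arbitrary finite quotients. Stebe \cite{Ste1} proved that $SL_2(\Z)$ is conjugacy
separable. Liu \cite{Liu} proved that finite quotients distinguish a given conjugacy class of $\MM(S)$
from all but finitely many others, and left conjugacy separability open. Recently Xu \cite{Xu1} proved
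that lattices in $PSL_2({\mathbb C})$ are profinitely rigid among themselves, and that their profinite
completions have no new outer automorphisms (see also \cite{Hou}). Applied to mapping tori, this
settles the case of pseudo-Anosov classes. These works use the full profinite completion of a
$3$-manifold group and the theory of virtually special groups, which give no control on finite
$p$-quotients.

Our main result is the following.

{\bf Theorem 1.2.} {\it Let $p$ be a prime and let $k\ge1$. Then $\TT_{p^k}(S)$ is conjugacy
$p$-separable.}

The proof also works for the class of all finite groups.

{\bf Theorem 1.3.} {\it The group $\TT_q(S)$ is conjugacy separable for every $q\ge1$. In particular,
$\MM(S)$ is conjugacy separable.}

{\bf Corollary 1.4.} {\it The pure braid groups are conjugacy $p$-separable for every $p$, and the
braid groups are conjugacy separable.}

We treat the two cases together. Throughout, $p$ is a prime, and $\CC$ is either the class of finite
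$p$-groups or the class of all finite groups. A {\it $\CC$-number} is the order of a group in $\CC$.
We denote by $\Z_\CC$ and $\hp=\hp_1(S)$ the pro-$\CC$ completions of $\Z$ and $\pi=\pi_1(S)$. The
group $\MM(S)$ embeds in the profinite group $\Out(\hp)$. We give it the induced topology, and denote
its closure by $\overline\MM(S)$. The three statements above are deduced in Section 6 from the
following.

{\bf Theorem 1.5.} {\it Let $q$ be a $\CC$-number, with $q>1$ if $\CC$ is the class of $p$-groups. Let
$f,g\in\TT_q(S)$ and $\phi\in\overline\MM(S)$ satisfy $\phi f\phi^{-1}=g$. Then there exists
$h\in\MM(S)$ such that $hfh^{-1}=g$, and such that $h$ and $\phi$ act in the same way on
$H_1(S,\Z/q)$ and on the set of punctures.}

For pseudo-Anosov classes we determine all the conjugating elements.

{\bf Theorem 1.6.} {\it Let $f\in\MM(S)$ be pseudo-Anosov and let $\phi\in\overline\MM(S)$. Then
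$\phi f\phi^{-1}\in\MM(S)$ if and only if $\phi\in\MM(S)\cdot\cl f$.}

For the class of all finite groups, Theorem 1.6 follows from \cite{Xu1}. Our proof is different and
uses no virtual specialness. We make no claim about finite index subgroups other than the $\TT_q(S)$,
nor about outer automorphism groups of free groups.

The idea of reading periodic orbits from Lefschetz numbers of finite covers is Liu's \cite{Liu}. He
separates the orbits by the conjugacy separability of $3$-manifold groups. This is not available for
$p$-groups, where orbits of opposite indices could cancel. In Section 3 we exclude cancellation by
puncturing the surface at fixed points, one after the other. This relies on an injectivity theorem of
Hoshi and Mochizuki \cite{HM1}, recalled in Section 2. (A drilling construction, for curves in
$3$-manifolds, is also used in \cite{Xu1,Xu2}.) In Section 4 we recover the reduction system by means
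of a criterion of Mochizuki \cite{Moc}. In Section 5 we prove Theorem 1.6. There, Fried's transverse
pairs of pants \cite{Fri} encode a horseshoe by a homomorphism to a free group, and a positivity
argument of Liv\v{s}ic type shows that this homomorphism remains discrete after conjugation by $\phi$.
Section 6 treats the periodic pieces and the gluing. Three technical lemmas are postponed to Section 7.

\section{Completions and fixed point indices}

Let $\bar S$ be the compact surface obtained by replacing each puncture with a boundary circle. A {\it
peripheral loop} is an element of $\pi$ that goes once positively around a puncture. If $\sigma$ is a
multicurve, the components of $S\setminus\sigma$ are called {\it pieces}. We use the following known
facts.

\begin{itemize}
\item
The group $\pi$ is conjugacy separable \cite{Ste2} and conjugacy $p$-separable \cite{Par}. Together
with Property A \cite{Gro}, this gives the embedding $\MM(S)\subset\Out(\hp)$.
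\item
The group $\hp$ has trivial center. If $m$ is a peripheral loop and $n\ne0$, the centralizer of $m^n$
in $\hp$ is $\cl m\simeq\Z_\CC$.
\item
A multicurve decomposes $\hp$ as a graph of pro-$\CC$ groups, with vertex groups $\hp_1(Y)$, where $Y$
ranges over the pieces. The vertex, edge and peripheral subgroups are self-normalizing and pairwise
non-conjugate (see \cite{Moc}, Section 1, for the last two items).
\end{itemize}

Let $x\in S$. Let $\Pi_2$ be the pro-$\CC$ completion of the fundamental group of the space of ordered
pairs of distinct points of $S$. The first projection $\Pi_2\to\hp$ has kernel
$K=\hp_1(S\setminus x)$.

{\bf Theorem 2.1} (Hoshi, Mochizuki \cite{HM1}, Theorem B). {\it Consider an automorphism of $\Pi_2$
which preserves the kernels of both projections, and permutes the peripheral subgroups of $K$ and those
of $\hp$. If it induces an inner automorphism of $\hp$, then it is inner.}

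Let $\MM(S,x)$ be the stabilizer of the puncture $x$ in $\MM(S\setminus x)$. By the Birman exact
sequence, it is also the preimage of $\MM(S)$ in $\Aut(\pi)$.

{\bf Lemma 2.2.} {\it The inclusion $\MM(S,x)\to\MM(S\setminus x)$ extends to a continuous
homomorphism from the closure of $\MM(S,x)$ in $\Aut(\hp)$ to $\overline\MM(S\setminus x)$.}

{\bf Proof.} The group $\MM(S,x)$ acts on $\Pi_2$ up to conjugation by $K$. Let $A$ be the closure of
its image in $\Aut(\Pi_2)/\Inn(K)$. By Theorem 2.1, an element of $A$ which acts trivially on $\hp$ is
represented by conjugation by an element of $\Pi_2$. This element lies in $K$, because $\hp$ has
trivial center. So the compact group $A$ is isomorphic to the closure of $\MM(S,x)$ in $\Aut(\hp)$, and
it maps continuously to $\Out(K)$. \qed

We identify $\hp$ with $\Inn(\hp)$. A {\it lift} of $f\in\MM(S)$ is an automorphism of $\hp$ which
represents $f$. We write $s\sim t$ if two lifts are conjugate by an element of $\hp$. A lift is {\it
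peripheral} if it fixes a $\hp$-conjugate of a peripheral loop.

Represent $f$ by a homeomorphism of $\bar S$. Each fixed point $x$ defines a lift $t_x$, up to
conjugation by $\pi$. We denote by $\ind(t)$ the fixed point index of the set $\{x;\ t_x\sim t\}$,
which is a union of Nielsen classes (see \cite{Jia}). If $U$ is an open characteristic subgroup of
$\hp$, the coset $Ut$ determines a lift $t_U$ of the homeomorphism to the corresponding cover
$\bar S_U$. The fixed points of $t_U$ lie over the points $x$ such that a conjugate of $t_x$ belongs to
$Ut$. Over each such point there are $c$ of them, where $c$ is the number of elements of $\hp/U$ fixed
by $t$. There are finitely many non-empty Nielsen classes. So, for all small enough $U$,
\begin{equation}\label{lef}
c\cdot\ind(t)=L(t_U)=1-{\rm tr}\big(t\,|\,H_1(U,\Z_p)\big)+b_2(S)\,,
\end{equation}
where $L$ is the Lefschetz number. The second equality holds for every $U$.

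{\bf Lemma 2.3.} {\it
\begin{enumerate}
\item
If an isomorphism $\Phi:\hp_1(S)\to\hp_1(S')$ conjugates $f$ to $g\in\MM(S')$, then
$\ind(\Phi t\Phi^{-1})=\ind(t)$ for every lift $t$ of $f$.
\item
Suppose $\ind(t)\ne0$, and fix $U$. If $t'$ is a lift of a mapping class $f'$ and is close enough to
$t$, then $t'_U$ has a fixed point, whatever homeomorphism represents $f'$.
\end{enumerate}}

{\bf Proof.} Part (1) follows from (\ref{lef}). For Part (2) we may shrink $U$ so that $L(t_U)\ne0$.
The right hand side of (\ref{lef}) is a continuous $\Z_p$-valued function of $t$, so $L(t'_U)\ne0$.
\qed

If $X\subset S$ is a finite set invariant under a homeomorphism $f$, we denote by $f_X$ the restriction
of $f$ to $S\setminus X$. An outer isomorphism $\hp_1(S)\to\hp_1(S')$ is {\it admissible} if it is a
limit of outer isomorphisms induced by orientation preserving homeomorphisms. Lemma 2.2 has the
following immediate consequence.

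{\bf Corollary 2.4.} {\it Let $f,g$ be homeomorphisms fixing $x\in S$ and $x'\in S'$, respectively.
Let $\Phi$ represent an admissible isomorphism $\phi$, and suppose $\Phi t_x\Phi^{-1}\sim t_{x'}$. Then
some admissible isomorphism $\hp_1(S\setminus x)\to\hp_1(S'\setminus x')$ conjugates $f_{\{x\}}$ to
$g_{\{x'\}}$, sends the puncture $x$ to $x'$, and gives back $\phi$ when these punctures are filled in.}
\qed

Suppose that $f$ has infinite order. The lifts of the powers of $f$ form a group
$\GG(f)\simeq\hp\rtimes\Z$. It contains the fundamental group $G(f)\simeq\pi\rtimes\Z$ of the mapping
torus, and every homomorphism from $G(f)$ to a pro-$p$ group extends to $\GG(f)$. A point $x\in S$
fixed by $f^n$, $n\ge1$, defines a {\it closed orbit} of period $n$ of the suspension flow. We regard it
as a conjugacy class of $G(f)$, namely that of $t_x^{-1}$, where $t_x$ is the lift of $f^n$ defined by
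$x$.

\section{Periodic orbits of pseudo-Anosov homeomorphisms}

In this section all mapping classes fix each puncture. We say that a class is {\it reducible} if it
fixes the isotopy class of an oriented essential simple closed curve, and {\it $\CC$-reducible} if it is
a limit of reducible classes. Powers of a $\CC$-reducible class are $\CC$-reducible.

A pseudo-Anosov class is always represented by a pseudo-Anosov homeomorphism \cite{FLP}. This extends
to $\bar S$ through its action on the directions at the punctures. We write $\Fix(f)$ for its set of
fixed points in $S$. If $x\in\Fix(f)$, then $f_{\{x\}}$ is again pseudo-Anosov. The local index $i(x)$
of a fixed point with $k$ prongs is $1-k$ if the prongs are fixed, and $1$ otherwise. In the first case,
the boundary circle over $x$ has fixed points of $f_{\{x\}}$, all in one Nielsen class, of total index
$-k$. In the second case it has none. In both cases the circle has index $i(x)-1$. The same description
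applies to every boundary circle of $\bar S$.

The following is proved in Section 7. A {\it positive word} is a non-empty product of elements of a
given basis of a free group.

{\bf Lemma 3.1.} {\it Let $f$ be a pseudo-Anosov homeomorphism whose singularities are all punctures.
Let $N$ be large enough, and set $h=f^N$. There exist a free group $F$ with basis $c_1,\dots,c_r$,
$r\ge2$, an $h$-invariant set $X\subset\Fix(h^2)$, and homomorphisms
\[
\theta:F\to G(h)\,,\qquad\rho:G(h_X)\to F\,,\qquad u:G(h_X)\to\Z\,,
\]
with the following properties.
\begin{enumerate}
\item
$\theta$ is onto, and it sends each positive word of length $n$ to a closed orbit of period $n$.
\item
$u(\gamma)\ge0$ for every closed orbit $\gamma$ of $h_X$. If $u(\gamma)=0$, then $\rho(\gamma)$ is
conjugate to a positive word, and $\theta\rho(\gamma)$ is conjugate to the image of $\gamma$ in $G(h)$.
\item
Every positive word is conjugate to $\rho(\gamma)$ for some closed orbit $\gamma$ with $u(\gamma)=0$.
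\end{enumerate}}

Only Part (1) is needed before Section 5.

{\bf Lemma 3.2.} {\it Let $f$ be pseudo-Anosov. Suppose that $f_X$ is not $\CC$-reducible whenever
$X\subset\Fix(f)$ has one or two elements. Then, for all $x\in\Fix(f)$, the lift $t_x$ is not peripheral
and $\ind(t_x)\ne0$.}

{\bf Proof.} Suppose that $t_x$ is peripheral. Then $t_x\sim m^at_0$, where $m$ is a peripheral loop,
$t_0\in\Aut(\pi)$ fixes $m$, and $a\in\Z_\CC$. So $t_x$ is a limit of elements of $\MM(S,x)$ which fix a
peripheral loop. Such an element preserves the boundary of a disk containing $x$ and one puncture. By
Lemma 2.2, $f_{\{x\}}$ is $\CC$-reducible: a contradiction. The same argument shows that the lift of
$f_{\{x\}}$ defined by another point $y\in\Fix(f)$ is not peripheral.

Let $e(x)$ be the sum of the numbers $\ind(s)$ over the classes of lifts $s$ of $f_{\{x\}}$ which are
peripheral at the puncture $x$. The boundary circle over $x$ contributes $i(x)-1$. We have just seen
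that interior fixed points do not contribute. Neither does another boundary circle. Indeed, after
filling in $x$, a lift peripheral at $x$ becomes conjugate to $t_x$, while a lift peripheral at another
puncture remains peripheral. Hence $e(x)=i(x)-1$.

Suppose $t_{x'}\sim t_x$. Then $t_{x'}$ is not peripheral, so $x'\in S$. By Corollary 2.4 and Lemma 2.3
we have $e(x')=e(x)$, that is, $i(x')=i(x)$. So $\ind(t_x)$ is a positive multiple of $i(x)\ne0$. \qed

{\bf Theorem 3.3.} {\it A pseudo-Anosov class is not $\CC$-reducible.}

{\bf Proof.} Suppose that $f$ is pseudo-Anosov and $\CC$-reducible.

{\bf Step 1.} {\it The class $f_{\Fix(f)}$ is $\CC$-reducible.}

Choose $X\subset\Fix(f)$ maximal such that $f_X$ is $\CC$-reducible, and suppose that there exists
$x\in\Fix(f)\setminus X$. By maximality, Lemma 3.2 applies to $f_X$, so $\ind(t_x)\ne0$. Write
$f_X=\lim f_k$, where $f_k$ is a homeomorphism which is the identity near the boundary and near an
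essential curve $c_k$. By Lemma 2.3(2), for large $k$ there are fixed points $x_k$ of $f_k$ such that
suitable representatives of the $t_{x_k}$ converge to $t_x$. We can move $x_k$ in its Nielsen class so
that it lies neither on the boundary nor on $c_k$. Then $t_{x_k}$ is reducible as a mapping class of the
surface with one more puncture. By Lemma 2.2, $f_{X\cup\{x\}}$ is $\CC$-reducible: a contradiction.

{\bf Step 2.} {\it We can assume that all singularities are punctures, and that $\ind(t_x)\ne0$ for all
$n\ge1$ and all $x\in\Fix(f^n)$.}

Let $M$ be the mapping torus of $f$ on the complement of the singular points. After replacing $f$ by a
power, we can assume that $X=\Fix(f)$ contains the singular points and, by Lemma 3.1, that the closed
orbits of period one generate $H_1(M,\Z)$. Let $\epsilon\in H^1(M,\Z/2)$ be the orientation character of
the unstable line field. Its Bockstein is a torsion element of $H^2(M,\Z)\simeq H_1(\bar M,\partial\bar
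M;\Z)$, where $\bar M$ is the compact mapping torus. A torsion element comes from $H_1(M,\Z)$, so it is
represented by a combination of orbits of points of $X$. Therefore the Bockstein vanishes on the
complement of these orbits, and $\epsilon$ lifts to a homomorphism $G(f_X)\to\Z$. This extends to
$\GG(f_X)\to\Z_p$. So fixed points $x,y$ of $f_X^n$ with $t_x\sim t_y$ have the same value of
$\epsilon$.

An interior fixed point has index $-1$ if $\epsilon=0$, and index $1$ if $\epsilon=1$. A boundary circle
with fixed points has negative index and $\epsilon=0$. So all the terms of $\ind(t_x)$ have the same
sign. By Step 1, we may replace $f$ by $f_X$.

{\bf Step 3.} {\it We obtain a contradiction.}

Let $A=H_1(S,\F_p)$, and let $\tilde S$ be the cover with deck group $A$. Take $h=f^N$ as in Lemma 3.1,
acting trivially on $A$. The images of the $\theta(c_i)$ generate the quotient $A\times\Z$ of $G(h)$,
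and all have the same degree. So, for large $n$, the closed orbits of period $n$ represent every element
of $A\times\Z$ of the corresponding degree. In other words, each lift of $h^n$ to $\tilde S$ has a fixed
point. By Step 2 and Lemma 2.3(2), the same is true for every homeomorphism $h'$ whose class is close
enough to $h^n$.

We can take for $h'$ a homeomorphism which fixes an essential curve $c$ pointwise and acts trivially on
$A$. The homology groups of the one or two components of $S\setminus c$ map to proper subgroups of $A$.
Choose $a\in A$ outside these subgroups. Let $\tilde h'$ be a lift of $h'$ which fixes a point over $c$.
It commutes with $A$, so it preserves each component of the preimages of $c$ and of $S\setminus c$. Then
$a\tilde h'$ preserves none of them, and has no fixed point. \qed

{\bf Corollary 3.4.} {\it Let $f$ be pseudo-Anosov. The lifts $t_x$, $x\in\Fix(f)$, are up to
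conjugation exactly the non-peripheral lifts of non-zero index. Hence, if an isomorphism
$\hp_1(S)\to\hp_1(S')$ matches the classes of peripheral loops and conjugates $f$ to a pseudo-Anosov
class $g$, then the induced isomorphism $\GG(f)\to\GG(g)$ and its inverse send closed orbits to
conjugates of closed orbits.}

{\bf Proof.} Apply Theorem 3.3, Lemma 3.2 and Lemma 2.3(1) to the powers of $f$ and $g$. \qed

\section{Reduction systems}

A mapping class is {\it pure} if it fixes each puncture, each oriented curve of its canonical reduction
system $\sigma$ and each piece, and is the identity or pseudo-Anosov on each piece. The elements of
$\TT_q(S)$ are pure for $q\ge3$ (\cite{Iva}, Corollary 1.8). We represent a pure class by a
homeomorphism which preserves disjoint annuli around the curves of $\sigma$, and which is the identity
or a pseudo-Anosov homeomorphism on each compact complementary piece. The twist in an annulus between
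two identity pieces is not zero.

For an open subgroup $U$ of $\hp$, let $\sigma_U$ be the preimage of $\sigma$ in $S_U$. Let
$E_U(\sigma)\subset U^{\rm ab}$ be the submodule generated by the peripheral loops and the curves of
$\sigma_U$. Let $V_U(\sigma)$ be the submodule generated by the homology of the pieces of $\sigma_U$.

{\bf Theorem 4.1} (Mochizuki \cite{Moc}, Theorem 1.6(ii)). {\it Let $\sigma,\sigma'$ be multicurves and
let $\Phi\in\Aut(\hp)$. Suppose that $\Phi$ maps $E_U(\sigma)$ onto $E_{\Phi U}(\sigma')$ and
$V_U(\sigma)$ onto $V_{\Phi U}(\sigma')$ for every open $U$. Then $\Phi$ is induced by an isomorphism
between the two graphs of pro-$\CC$ groups, the punctures being included as open edges.}

{\bf Lemma 4.2.} {\it Let $f\in\TT_p(S)$ be pure. A lift $t$ has non-zero index if and only if
$t\sim t_x$ for some fixed point $x$ in a compact piece.}

{\bf Proof.} The Lefschetz number of $t_U$ is the sum of those of the invariant lifted pieces, since
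annuli and circles contribute zero. So $\ind(t)$ is the sum of the indices, computed in the pieces, of
the fixed points $x$ with $t_x\sim t$. An identity piece $Y$ contributes $\chi(Y)<0$. A boundary circle
of a pseudo-Anosov piece also contributes a negative number.

It remains to consider $t=t_x$, where $x$ is interior to a pseudo-Anosov piece $Y$. Since $f\in\TT_p(S)$,
the group $\cl t$ is pro-$\CC$. So its fixed set in the pro-$\CC$ tree of the decomposition is a subtree
(\cite{Rib}, Chapter 4). It fixes a vertex $v$ with stabilizer $\hp_1(Y)$. It fixes no edge at $v$,
because it is not peripheral in $Y$ (Corollary 3.4). So $v$ is its only fixed vertex. It follows that
$t_y\sim t_x$ holds only if $y$ lies in $\bar Y$ and the two lifts are conjugate by $\hp_1(Y)$. Thus
$\ind(t)$ can be computed in $Y$, where it is not zero by Corollary 3.4. \qed

{\bf Proposition 4.3.} {\it Let $f,g\in\MM(S)$ have canonical reduction systems $\sigma,\sigma'$, and
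let $\phi\in\overline\MM(S)$ conjugate $f$ to $g$. Then $\phi$ is induced by an isomorphism of the
graphs of groups. Moreover, there exists $k\in\MM(S)$ with $k(\sigma)=\sigma'$ such that $k^{-1}\phi$
acts trivially on the dual graph of $\sigma$, and fixes the conjugacy class of each oriented curve of
$\sigma$ and of each peripheral loop.}

{\bf Proof.} Passing to powers, we assume that $f,g\in\TT_p(S)$ are pure. Let $\Phi$ represent $\phi$.
The submodules in Theorem 4.1 have torsion free quotients, so we may work in $H=H_1(U,\Q_\ell)$, where
$\ell$ is a prime $\CC$-number. We may also assume that $U$ is characteristic, since the subspaces
attached to a larger subgroup are the images of those attached to $U$.

Let $t$ be a lift of $f$. We replace $t$ by a suitable power. Then $t_U$ preserves all the lifted pieces
and annuli, it is the identity on the lifted identity pieces, and Lemma 3.1(1) holds for $t_U$ on each
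lifted pseudo-Anosov piece, with its singular points removed. We arrange the same for $\Phi t\Phi^{-1}$.
Let $W\subset H$ be the span of the peripheral loops and of the classes of the elements $ss'^{-1}$,
where $s,s'\in Ut$ have non-zero index. By Lemma 2.3, $\Phi$ maps $W$ onto the analogous subspace for
$\Phi t\Phi^{-1}$.

{\bf Claim.} {\it $W$ is spanned by the peripheral loops, the curves of $\sigma_U$, and the homology of
the lifted pseudo-Anosov pieces.}

By Lemma 4.2, $W$ is spanned by the peripheral loops, by $(t-1)H$, and by the cycles
$t_U(\alpha)-\alpha$, where $\alpha$ is a path between fixed points of $t_U$ in the pieces. For such a
path, or for a loop $\alpha$, the cycle $t_U(\alpha)-\alpha$ is carried by the annuli and the
pseudo-Anosov pieces, and has intersection number zero with each curve of $\sigma_U$. This gives one
inclusion. Conversely, $W$ contains the homology of each pseudo-Anosov piece by Lemma 3.1(1). It contains
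a curve between two identity pieces because the twist along that curve is not zero. This proves the
claim.

For the intersection form on $H$, the subspace $E=W\cap W^\perp$ is therefore spanned by $E_U(\sigma)$,
and $E^\perp$ is spanned by $V_U(\sigma)$. The automorphism $\Phi$ preserves this form, being a limit of
automorphisms induced by homeomorphisms. So Theorem 4.1 applies.

Orient a curve $c\in\sigma$ as the boundary of an adjacent piece, and orient the corresponding curve
$c'\in\sigma'$ accordingly. Then $\Phi(c)$ is conjugate to $c'^\lambda$ for some
$\lambda\in\Z_\CC^\times$. Take $U$ such that a lift $\tilde c$ of $c$ is non-separating, for instance
the mod $p$ homology cover. Intersection with $\tilde c$ counts the passages through the corresponding
edge of the dual graph of $\sigma_U$. Now $\Phi$ respects both the intersection form and the projections
to the homology of the dual graphs. Hence $\lambda=1$. Peripheral loops go to conjugates of peripheral
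loops by continuity. Finally, corresponding pieces have the same number of ends and fundamental groups
of the same rank. So the isomorphism of dual graphs is induced by a mapping class $k$. \qed

In particular, for each piece $Y$ of $f$ there is a corresponding piece $Y'$ of $g$, and an outer
isomorphism $\phi_Y:\hp_1(Y)\to\hp_1(Y')$ which matches the classes of peripheral loops. If $f,g$ are
pure, then $\phi_Y$ conjugates $f|_Y$ to $g|_{Y'}$. So $Y'$ is pseudo-Anosov if and only if $Y$ is.

{\bf Proposition 4.4.} {\it Let $f,g$ be pure and conjugate by an admissible isomorphism $\phi$. Let
$X$ be a set of fixed points of $f$ in a pseudo-Anosov piece $Y$. Then there are a set $X'\subset Y'$ of
fixed points of $g$, and an admissible isomorphism which conjugates $f_X$ to $g_{X'}$, sends $X$ to $X'$
and $Y\setminus X$ to $Y'\setminus X'$, and gives back $\phi$ when $X$ and $X'$ are filled in.}

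{\bf Proof.} By induction we may assume $X=\{x\}$. Choose a representative $\Phi$ of $\phi$ which maps
$\hp_1(Y)$ onto $\hp_1(Y')$. By Corollary 3.4, there is a fixed point $x'\in Y'$ such that
$\Phi t_x\Phi^{-1}$ agrees on $\hp_1(Y')$ with a $\hp_1(Y')$-conjugate of $t_{x'}$. These two lifts of
$g$ are then equal, because $\hp_1(Y')$ has trivial centralizer in $\hp$. Now apply Corollary 2.4. By
Proposition 4.3, the new isomorphism sends $Y\setminus X$ to a piece of $g_{X'}$. Filling in shows that
this piece is $Y'\setminus X'$. \qed

\section{Rigidity of pseudo-Anosov pieces}

In this section we prove the following. Theorem 1.6 follows by applying it to pure powers of $f$ and of
$\phi f\phi^{-1}$, with $Y=S$.

{\bf Proposition 5.1.} {\it Let $f,g$ be pure and conjugate by an admissible isomorphism $\phi$, and let
$Y$ be a pseudo-Anosov piece of $f$. Then $\phi_Y=kz$, where $k:Y\to Y'$ is an orientation preserving
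homeomorphism and $z\in\cl{f|_Y}$.}

We need three lemmas. A {\it cycle} of a finite directed graph is a closed directed path. {\it Almost
every} cycle means every cycle except the powers of finitely many. An edge $e$ goes from $e^-$ to $e^+$,
and $\N=\{0,1,2,\dots\}$.

{\bf Lemma 5.2.} {\it Let $\Gamma$ be a finite strongly connected directed graph which is not a circle.
Let $w$ be a $\Z_p$-valued function on the edges whose sum over almost every cycle lies in $\N$. Then
there is a $\Z_p$-valued function $\varphi$ on the vertices such that
$w(e)+\varphi(e^-)-\varphi(e^+)\in\N$ for all $e$.}

{\bf Proof.} Given a cycle $\gamma$, choose a cycle $\delta$ at the same vertex which does not commute
with it. Then $nw(\gamma)+w(\delta)=w(\gamma^n\delta)\in\N$ for all large $n$, so $w(\gamma)\in\N$. Fix a
vertex $v_0$. The sums of $w$ over the directed paths from $v_0$ to $v$ lie in a translate of $\N$, as
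one sees by adding a fixed return path. Let $\varphi(v)$ be the least of them. \qed

The next two lemmas are proved in Section 7. We denote by $F^{(p)}$ the pro-$p$ completion of a free
group $F$ with a given finite basis. Lemma 5.4 is a pro-$\CC$ variant of Grossman's Property A.

{\bf Lemma 5.3.} {\it Let $\Gamma$ be a finite strongly connected directed graph, and let
$\lambda:\pi_1(\Gamma)\to F^{(p)}$ be a homomorphism with non-abelian image. Suppose that $\lambda$ sends
almost every cycle to a conjugate of a positive word. Then $\lambda$ maps a finite index subgroup of
$\pi_1(\Gamma)$ into a conjugate of $F$.}

{\bf Lemma 5.4.} {\it Let $\pi$ be a free group of finite rank $\ge2$, let $\bar G$ be a closed subgroup
of $\Aut(\hp)$ containing $\hp$, and let $U$ be an open characteristic subgroup of $\hp$. Let
$\omega:U\to\bar G$ be a continuous homomorphism such that $\omega(y)$ is conjugate to $y$ in $\bar G$
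for all $y\in U$. Then there exists $z\in\bar G$ such that $\omega(y)=z(y)$ for all $y\in U$.}

{\bf Proof of Proposition 5.1.} It suffices to prove the statement after taking powers and after
removing fixed points as in Proposition 4.4. So we may assume that $Y$ has at least three punctures, that
all the singularities of $f|_Y$ are punctures, and that the conclusion of Lemma 3.1 holds for $h=f|_Y$.
Let $F,X,\theta,\rho,u$ be given by that lemma.

From now on $f,g$ denote the restrictions to $Y,Y'$, and $\pi=\pi_1(Y)$, $\pi'=\pi_1(Y')$. Proposition
4.4, applied to the squares, gives $X'\subset Y'$ and an isomorphism
\[
\Phi_X:\GG(f_X^2)\to\GG\big((g^2)_{X'}\big)
\]
which matches the closed orbits, by Corollary 3.4. After filling in, it is compatible with an isomorphism
$\Phi:\GG(f)\to\GG(g)$ induced by a representative $\Phi$ of $\phi_Y$. We extend $\rho$ and $u$ to
$\GG(f_X)$, with values in $F^{(p)}$ and $\Z_p$.

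Take a Markov partition of $(g^2)_{X'}$ with the punctures on the boundaries of the rectangles
(\cite{FLP}, Expos\'es 9 and 10). Its transition graph $\Gamma$ is strongly connected, is not a circle,
and comes with a homomorphism $\mu:\pi_1(\Gamma)\to G((g^2)_{X'})$. Almost every cycle is mapped to a
closed orbit, the exceptions being the cycles that code a puncture. Every closed orbit has a positive
power which is the image of a cycle. Set $j=\Phi_X^{-1}\circ\mu$. Then $j$ sends almost every cycle to a
conjugate of a closed orbit of $f_X$.

{\bf Step 1.} {\it There exist a strongly connected subgraph $\Gamma_0$ on whose cycles $uj$ vanishes,
and a finite index subgroup $W$ of $\pi_1(\Gamma_0)$, such that a conjugate $\kappa$ of $\rho j|_W$ maps
$W$ onto a finite index subgroup of $F$.}

By Lemma 3.1(2) and Lemma 5.2, $uj$ is given by weights in $\N$ on the edges of $\Gamma$. Let
$\Gamma_1,\dots,\Gamma_s$ be the strongly connected components of the subgraph of weight zero, and let
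$L_i=\rho j(\pi_1(\Gamma_i))$. By Lemma 3.1(3), every positive word has a positive power which is
conjugate in $F^{(p)}$ into some $L_i$.

If $L_i$ is abelian, it lies in a procyclic group, so its image in $H_1(F,\Q_p)$ lies in a line.
Otherwise, by Lemma 3.1(2) and Lemma 5.3, a finite index subgroup of $L_i$ is conjugate to a finitely
generated subgroup $F_i$ of $F$. Suppose that all the $F_i$ have infinite index.

Consider the Stallings graph of $F_i$. From each vertex some positive word cannot be read. Indeed,
otherwise each letter would act injectively, hence bijectively, on the finite set of vertices reachable
from that vertex, and the graph would be a covering of the rose. Treating the vertices one after the
other, we obtain a positive word $w_i$ which can be read from no vertex. Choose a positive word $w$ which
contains all the $w_i$, and whose homology class avoids the lines above. No positive power of $w$ is
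conjugate in $F$ to an element of $F_i$. Since $F$ is conjugacy $p$-separable, the same holds in
$F^{(p)}$. So no positive power of $w$ is conjugate into an $L_i$: a contradiction.

{\bf Step 2.} {\it Let $\bar G$ be the closure of $G(f)$ in $\Aut(\hp)$. There exists $z\in\bar G$ such
that $\Psi=\Phi z$ maps a finite index subgroup of $\pi$ into $\pi'$.}

Define $\alpha,\beta:W\to\bar G$ as follows: $\alpha=\theta\kappa$, and $\beta$ is $j$ followed by
filling in $X$. Note that $\Phi(\beta(W))\subset G(g)$. For almost every cycle $\gamma\in W$, the element
$j(\gamma)$ is conjugate to a closed orbit $\delta$ with $u(\delta)=0$. Then $\kappa(\gamma)$ and
$\rho(\delta)$ are conjugate in $F^{(p)}$, hence in $F$. By Lemma 3.1(2), $\alpha(\gamma)$ and
$\beta(\gamma)$ are conjugate.

The cycles in $W$ form a monoid. This monoid generates $W$, because a finite connected cover of
$\Gamma_0$ is strongly connected. So it is dense in the profinite completion $\widehat W$. The
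exceptional cycles lie in finitely many procyclic subgroups, which are nowhere dense. Hence the
continuous extensions of $\alpha$ and $\beta$ take conjugate values at every point of $\widehat W$. In
particular they have the same kernel, so $\beta=\omega\alpha$ for a continuous homomorphism $\omega$ on
$\alpha(\widehat W)$.

The group $\alpha(W)$ has finite index in $G(f)$. So $\alpha(\widehat W)$ contains an open characteristic
subgroup $U$ of $\hp$. Let $z$ be given by Lemma 5.4. The group $\alpha(W)\cap U$ has finite index in
$\pi$, and $\Phi z$ maps it into $G(g)\cap\hp'=\pi'$.

{\bf Step 3.} {\it The isomorphism $\Psi$ is induced by a homeomorphism.}

Let $m\in\pi$ be a peripheral loop. Then $\Psi(m)$ is conjugate in $\hp'$ to a peripheral loop $m'$, and
$\Psi(m)^n\in\pi'$ for some $n\ge1$. By conjugacy separability we can choose $m'$ so that
$\Psi(m)^n=m'^n$. Then $\Psi(m)\in\cl{m'}$, and so $\Psi(m)=m'$.

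Let $m_1,m_2$ be peripheral loops around two distinct punctures, let $m_i'=\Psi(m_i)$, and let $y\in\pi$.
By the above, $\Psi(y)$ conjugates $m_i'$ to an element of $\pi'$. By conjugacy separability again,
\[
\Psi(y)=y_1m_1'^{a_1}=y_2m_2'^{a_2}\,,\qquad\text{with }y_i\in\pi'\text{ and }a_i\in\Z_\CC\,.
\]
The classes of $m_1',m_2'$ are part of a basis of $H_1(Y',\Z)$, so $a_1\in\Z$. Thus $\Psi$ restricts to an
injective homomorphism $\pi\to\pi'$ which sends peripheral loops to peripheral loops. By Nielsen's
theorem (\cite{Hem}, Theorem 13.1) it is induced by a covering, which preserves the orientation. The
degree is one since $\chi(Y)=\chi(Y')$.

The image of $\bar G$ in $\Out(\hp)$ is $\cl f$, so the proposition follows. \qed

\section{Conjugacy separability of mapping class groups}

Let $Y$ be a surface with $\partial\bar Y\ne\emptyset$. Let $\Pi(Y)$ be the pro-$\CC$ completion of the
groupoid of paths in $\bar Y$ with ends in $\partial\bar Y$. Let $B(Y)$ be the group of automorphisms of
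$\Pi(Y)$ which fix every path contained in $\partial\bar Y$. The facts of Section 2 show that $B(Y)$ maps
onto the group of outer automorphisms of $\hp_1(Y)$ which fix the class of each peripheral loop. They
also show that the kernel is the central subgroup $Z(Y)\simeq\Z_\CC^{\pi_0(\partial\bar Y)}$ of boundary
twists. An element of $Z(Y)$ is induced by a homeomorphism if and only if it is {\it integral}, that is,
its coordinates lie in $\Z$. A homeomorphism of $\bar Y$ which is freely isotopic to the identity acts on
$\Pi(Y)$ by composing with boundary paths, so it commutes with $B(Y)$.

{\bf Lemma 6.1.} {\it Let $r,r'$ be orientation preserving homeomorphisms of $\bar Y$ of order $d$, where
$d$ and $q$ are $\CC$-numbers. Suppose that $\psi\in B(Y)$ satisfies $\psi r\psi^{-1}=r'$ on $\Pi(Y)$.
Then there is a homeomorphism $k$, equal to the identity on $\partial\bar Y$, such that $krk^{-1}=r'$,
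and such that the loop $k(\alpha)\psi(\alpha)^{-1}$ lies in $(r'-1)H_1(Y,\Z/q)$ for every
$\alpha\in\Pi(Y)$.}

{\bf Proof.} The maps $r,r'$ agree on $\partial\bar Y$, where they generate a free action. So the
orbifolds $O=\bar Y/\langle r\rangle$ and $O'=\bar Y/\langle r'\rangle$ have the same boundary. Moreover,
$\psi$ descends to an isomorphism $\bar\psi$ between their completed orbifold groupoids, which fixes the
boundary paths.

The completed orbifold groups are free pro-$\CC$ products of a free group and of the cyclic groups
generated by the cone loops $w_i$ (resp.\ $w'_i$). These cyclic groups represent the distinct conjugacy
classes of maximal non-trivial finite subgroups (\cite{Rib}, Chapter 7). So, after renumbering,
$\bar\psi(w_i)$ is conjugate to a generator $w_i'^{n_i}$ of $\langle w_i'\rangle$. In homology, $\sum
w_i$ and $\sum w_i'$ are both the opposite of the boundary class, and the $w_i'$ generate a direct sum of
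cyclic groups. Hence we can take $n_i=1$. The genera are equal, by a rank count. So there is an orbifold
homeomorphism $\bar k:O\to O'$ which is the identity on the boundary and matches the cone points as
$\bar\psi$ does.

Set $N=dq$. We modify $\bar k$ so that
\begin{equation}\label{err}
\bar k(\alpha)\bar\psi(\alpha)^{-1}=0\quad\text{in }H_1\big(\pi_1^{\rm orb}(O'),\Z/N\big)
\quad\text{for all paths }\alpha\,.
\end{equation}
First we ignore the cone points. Glue a connected surface $R$ of positive genus along the whole boundary
of the underlying surface $|O|$, and extend $\bar k^{-1}\bar\psi$ by the identity. An automorphism of a
pro-$\CC$ closed surface group multiplies the intersection form by a unit. Here the unit is $1$, because
$H_1(R)$ is fixed. The symplectic automorphisms modulo $N$ which fix $H_1(R)$ pointwise are all induced
by homeomorphisms supported in $|O|$. Indeed, in an adapted symplectic basis their group is generated by
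$Sp_{2\gamma}(\Z/N)$, where $\gamma$ is the genus of $|O|$, by the pushes of boundary circles along
loops, and by the twists along curves which surround one or two boundary circles. Since $R$ is connected,
the homology of the closed surface maps onto $H_1(|O|,\partial)$ and contains $H_1(|O|)$. So we can
achieve (\ref{err}) modulo the cone loops.

The remaining error is additive in $\alpha$, and vanishes on the boundary paths and on the cone loops. So
it is a homomorphism from the free module $H_1(|O|,\partial;\Z/N)$ to the span of the $w_i'$. By duality
it has the form $\sum_i\langle\gamma_i,\cdot\rangle w'_i$ for some loops $\gamma_i$. Pushing the cone
points along these loops removes it.

By (\ref{err}), the loop $\bar k(\alpha)\bar\psi(\alpha)^{-1}$ is trivial in the deck group $\Z/d$. So
$\bar k$ lifts to a homeomorphism $k$ which is the identity on $\partial\bar Y$, and $krk^{-1}=r'$.
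Finally, consider the quotient of $\pi_1^{\rm orb}(O')$ which is an extension of $\Z/d$ by
$H_1(Y,\Z/q)/(r'-1)H_1(Y,\Z/q)$. The extension is central, so this group is abelian, of exponent dividing
$N$. The last assertion thus follows from (\ref{err}). \qed

We will also use the following remark twice.

\begin{itemize}
\item[$(*)$]
Let $f$ be a permutation of a finite set $I$, and let $\xi\in\Z_\CC^I$ be such that $(1-f)\xi\in\Z^I$.
Then there exists $\xi'\in\Z^I$ with $\xi'\equiv\xi$ mod $q$ and $(1-f)\xi'=(1-f)\xi$.
\end{itemize}

Indeed, on each orbit, $\xi$ is the sum of an integer vector and a constant.

{\bf Proof of Theorem 1.5.} Choose a $\CC$-number $n$ such that $f^n$ and $g^n$ are pure. In the case of
$p$-groups we can take $n=p$, since $f^p,g^p\in\TT_{p^2}(S)$. Let $\sigma$ be the canonical reduction
system of $f$. In Steps 1 to 4 we assume that $\sigma\ne\emptyset$ or that $S$ has punctures.

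{\bf Step 1.} {\it We lift the equation to the groupoids of the pieces.}

We may replace $(\phi,g)$ by $(k^{-1}\phi,k^{-1}gk)$ for any $k\in\MM(S)$. So, by Proposition 4.3, we
assume that $\sigma$ is the reduction system of $g$ too, and that $\phi$ acts trivially on the dual graph
and fixes the classes of the oriented curves and of the peripheral loops. Then $f$ and $g$ permute these
oriented circles in the same way. Parametrize all the circles by ${\mathbb R}/\Z$, and choose
representatives of $f$ and $g$ which respect the parametrizations up to sign. These act on the disjoint
union of the compact pieces, they agree on its boundary, and their $n$-th powers are the identity there.

Set $\BB=\prod_YB(Y)$ and $Z=\prod_YZ(Y)$. Gluing defines a homomorphism $\BB\to\Out(\hp)$ whose kernel
lies in $Z$. By \cite{HM2}, Theorem B, the outer automorphisms of the graph of groups which are trivial on
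the graph and on each vertex group form the group $\Z_\CC^\sigma$ of profinite multitwists. So $\phi$ is
the image of an element of $\BB$, which we also call $\phi$. The image of $\xi\in Z$ is the element
$\bar\xi\in\Z_\CC^\sigma$ obtained by adding the coordinates on the two sides of each curve. On the
groupoids we have
\[
\phi f\phi^{-1}=\tau g\,,\qquad\text{with }\tau\in Z\text{ and }\bar\tau=0\,.
\]
We write $Z$ additively. Note that $f$ and $g$ act on $Z$ by the same permutation of the coordinates.

{\bf Step 2.} {\it There exist $\zeta\in Z$ and an integral $T\in Z$ such that $\tau=T+(1-f)\zeta$.}

We have $\phi f^n\phi^{-1}=(\tau+f\tau+\dots+f^{n-1}\tau)\,g^n$. On an identity piece of $f^n$, the
element $f^n$ is a boundary twist and commutes with $\phi$. On a pseudo-Anosov piece $Y$, Proposition 5.1
shows that the component of $\phi$ has the form
\begin{equation}\label{form}
k_0\,\xi\,z\,,\qquad k_0\text{ a homeomorphism in }B(Y),\quad\xi\in Z(Y),\quad z\in\cl{f^n|_{\bar Y}}\,.
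\end{equation}
In both cases $\phi f^n\phi^{-1}$ is induced by a homeomorphism. So $\tau+\dots+f^{n-1}\tau$ is integral.
Since $\Z_\CC/\Z$ has no $n$-torsion, the sum of the coordinates of $\tau$ over each $f$-orbit is an
integer. This gives $T$ and $\zeta$.

Set $\psi=\zeta^{-1}\phi$ and $g_1=Tg$. Then $g_1$ is a homeomorphism, and $\psi f\psi^{-1}=g_1$ on the
groupoids.

{\bf Step 3.} {\it There is a homeomorphism $k\in\BB$ such that $kfk^{-1}=g_1$ on the groupoids, and
such that $k(\alpha)\psi(\alpha)^{-1}$ vanishes in $H_1(S,\Z/q)$ for every path $\alpha$ of each
$\Pi(Y)$.}

Let $Y,fY,\dots,f^{m-1}Y$ be an orbit of pieces. It suffices to find a component $k_Y$ which conjugates
$f^m$ to $g_1^m$ on $\Pi(Y)$ and satisfies the homological condition. Indeed, we then set
$k_{f^jY}=g_1^jk_Yf^{-j}$ for $0<j<m$. The components of $\psi$ satisfy the same relation, and $g_1$ acts
as $g$ on the loops of the pieces. So the homological condition holds on $f^jY$ as well.

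Suppose that $Y$ is pseudo-Anosov, and write $\psi_Y$ in the form (\ref{form}). The element $z$ commutes
with $f^m$. So $(1-f^m)\xi$ is induced by a homeomorphism, and is integral. Replace $\xi$ by the element
$\xi'$ given by $(*)$, and replace $z$ by a close enough integer power of $f^n$. This gives $k_Y$.

Otherwise, $f^m|_{\bar Y}=\vartheta r$, where $\vartheta$ is freely isotopic to the identity and $r$ has
finite order $d$ dividing $n$. Since $\vartheta$ commutes with $\psi_Y$, the homeomorphism
$r'=\vartheta^{-1}g_1^m$ acts on $\Pi(Y)$ as $\psi_Yr\psi_Y^{-1}$. So $r'^d$ is isotopic to the identity
relative to the boundary. Hence $r'$ is freely isotopic to a map of finite order, and all its fractional
boundary twists are zero. After an isotopy relative to the boundary, we can thus assume that $r'$ has
order $d$. Let $k_Y$ be given by Lemma 6.1. It conjugates $\vartheta r$ to $\vartheta r'$. The
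homological condition holds because $r'$ acts on $H_1(Y,\Z/q)$ as $g^m$, and $g\in\TT_q(S)$.

{\bf Step 4.} {\it We construct $h$.}

After gluing, $k$ is a mapping class which acts as $\psi$ on $H_1(S,\Z/q)$, and $kfk^{-1}=\bar Tg$. Since
$\bar\tau=0$, the multitwist $(1-f)\bar\zeta=-\bar T$ is integral. By $(*)$, choose
$\zeta'\in\Z^\sigma$ such that $\zeta'\equiv\bar\zeta$ mod $q$ and $(1-f)\zeta'=-\bar T$. Set
$h=\zeta'k$. Then $hfh^{-1}=g$, and $h$ acts on $H_1(S,\Z/q)$ as $\bar\zeta\psi=\phi$. Both $h$ and
$\phi$ fix every puncture.

{\bf Step 5.} {\it We assume that $S$ is closed and $\sigma=\emptyset$.}

If $f$ is pseudo-Anosov, we apply Theorem 1.6. If $f=1$, we take $h$ close to $\phi$. In the remaining
case, $f$ and $g$ are represented by homeomorphisms of the same finite order $d>1$, and $q\le2$. Let
$\Phi$ represent $\phi$. For $0<j<d$, all the fixed points of $f^j$ and $g^j$ have index $1$. So Lemma
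2.3(1) gives a bijection $x\mapsto x'$ from $\Fix(f^j)$ to $\Fix(g^j)$ with
$\Phi t_x\Phi^{-1}\sim t_{x'}$.

Suppose $q=1$. By Corollary 2.4 and the punctured case, $(f^j)_{\{x\}}$ and $(g^j)_{\{x'\}}$ are
conjugate by a homeomorphism. So the rotation angles at $x$ and $x'$ are equal. By Nielsen's
classification of periodic maps \cite{Nie}, $f$ and $g$ are conjugate.

Suppose $q=2$. Then $f$ and $g$ are hyperelliptic involutions, these being the only non-trivial torsion
elements of $\TT_2(S)$. The bijection $x\mapsto x'$ is induced by a homeomorphism between the quotient
spheres, which lifts to a homeomorphism $h$ with $hfh^{-1}=g$. The mod $2$ homology of the orbifold
$S/\langle f\rangle$ is generated by the $t_x$, and contains $H_1(S,\F_2)$. So $h$ and $\phi$ agree on
$H_1(S,\F_2)$. \qed

{\bf Proof of Theorems 1.2 and 1.3.} The closure of $\TT_q(S)$ in $\Out(\hp)$ is a pro-$\CC$ group. For
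$q=p^k$ and the class of $p$-groups, this is because the automorphisms of a finitely generated pro-$p$
group which are trivial on its Frattini quotient form a pro-$p$ group. Suppose that $f,g\in\TT_q(S)$ are
conjugate in every quotient of $\TT_q(S)$ that belongs to $\CC$. By compactness, they are conjugate by an
element $\phi$ of this closure. Since $\phi$ acts trivially on $H_1(S,\Z/q)$, the element $h$ of Theorem
1.5 lies in $\TT_q(S)$. \qed

{\bf Proof of Corollary 1.4.} Let $S$ be the sphere with $n+1\ge3$ punctures. The pure braid group on $n$
strands is isomorphic to $\TT_p(S)\times\Z$, so it is conjugacy $p$-separable. The quotient of the braid
group by the full twist is the stabilizer of one puncture in $\MM(S)$. Let $b,b'$ be braids which are
conjugate in every finite quotient. By Theorem 1.5 with $q=1$, their images are conjugate in this
stabilizer. So $b'$ is conjugate to the product of $b$ and a power of the full twist. This power is
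trivial, because $b$ and $b'$ have the same exponent sum. \qed

\section{Three technical lemmas}

{\bf Proof of Lemma 3.1.} Give $S$ the flat structure in which $f$ stretches the horizontal direction and
contracts the vertical one. No leaf joins two punctures, and a given vertical segment meets every long
enough horizontal segment \cite{FLP}. Choose an embedded flat rectangle, with coordinates $R=[-2,2]^2$,
whose center is not on a leaf that ends at a puncture. Set $J_\delta=\{0\}\times[-\delta,\delta]$. The
least length of a horizontal segment with both ends on $J_\delta$ tends to infinity as $\delta\to0$. Fix
$\delta<1/2$ so small that every such segment, in either direction, meets $\{0\}\times(1/2,1)$ and later
meets $\{0\}\times(-1,-1/2)$.

Let $N$ be large and $h=f^N$. A {\it branch} $a$ is a subrectangle $V_a\subset R$ of full height which $h$
maps onto a subrectangle $H_a\subset R$ of full width. These rectangles are very thin. The $V_a$ are
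pairwise disjoint, and so are the $H_a$. A point of $[-1,1]^2$ whose image lies in $[-1,1]^2$ belongs to
some $V_a$. The order of the $V_a$ from left to right is the order in which the long horizontal segment
$h([-2,2]\times\{0\})$ runs through the $H_a$. Every cyclic word in the branches is the itinerary of a
unique periodic orbit.

{\bf Step 1.} {\it We construct Fried's pairs of pants} \cite{Fri}.

Let $a,b$ be branches, with $V_a$ to the left of $V_b$ and $H_a$ below $H_b$. Let $x_a\in V_a\cap H_a$ and
$x_b\in V_b\cap H_b$ be their fixed points. Let $x_{ab}\in V_a\cap H_b$ and $x_{ba}\in V_b\cap H_a$ form
the orbit of itinerary $ab$. Take an arc $\ell_a\subset V_a$ from $x_a$ to $x_{ab}$, and an arc
$\ell_b\subset V_b$ from $x_b$ to $x_{ba}$. We choose them $C^1$-close to straight segments, with no
periodic point other than their ends. Then $h(\ell_a)\subset H_a$ joins $x_a$ to $x_{ba}$, and
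$h(\ell_b)\subset H_b$ joins $x_b$ to $x_{ab}$. The four arcs bound a quadrilateral $Q=Q(a,b)$, and
\[
\partial Q=h(\ell_a+\ell_b)-(\ell_a+\ell_b)\,.
\]
So the union $P$ of $Q\times\{0\}$ and $(\ell_a\cup\ell_b)\times[0,1]$ is an embedded oriented surface in
the mapping torus, bounded by the orbits of the vertices. Any other closed orbit meets $P$ only in the
interior of $Q$, transversally, and with a sign that we take to be positive. We note two further
properties.
\begin{itemize}
\item[(i)]
If $V_c$ is strictly between $V_a$ and $V_b$, and $H_{c'}$ is strictly between $H_a$ and $H_b$, then
$V_c\cap H_{c'}$ lies in the interior of $Q$.
\item[(ii)]
$h$ sends the interior points of $Q$ that lie in $V_a\cup V_b$ outside $Q$.
\end{itemize}
For (ii), extend $\ell_a$ across $V_a$. The quadrilateral lies to the right of the oriented arc $\ell_a$
and to the left of $h(\ell_a)$, while $h$ preserves the orientation. The same applies to $\ell_b$.

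{\bf Step 2.} {\it We define $X$, $u$, $\rho$ and $\theta$, and prove Parts (2) and (3).}

Since $N$ is large, there is a branch $a_0$ with $V_{a_0}$ over $(-1,-1/2)$ and $H_{a_0}$ at height in
$(-\delta,-\delta/2)$. Likewise, there is a branch $b_0$ with $V_{b_0}$ over $(1/2,1)$ and $H_{b_0}$ at
height in $(\delta/2,\delta)$. Let $c_1,\dots,c_r$ be, from left to right, the branches $c$ such that
$V_c$ is strictly between $V_{a_0}$ and $V_{b_0}$, and $H_c$ is strictly between $H_{a_0}$ and $H_{b_0}$.
By the choice of $\delta$, there are further branches $a_i,b_i$, in the order
\[
a_1<c_1<b_1<a_2<c_2<b_2<\dots<a_r<c_r<b_r\,,
\]
such that each $H_{a_i}$ is below all the $H_{c_j}$, and each $H_{b_i}$ is above them. Set
$Q_i=Q(a_i,b_i)$ for $0\le i\le r$. Let $P_i$ be the corresponding surfaces, and let $X$ be the set of all
their vertices.

The quadrilaterals $Q_1,\dots,Q_r$ are disjoint, so $P_1,\dots,P_r$ are disjoint. The transverse crossings
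with these surfaces define a homomorphism $\rho$ from $G(h_X)$ to the free group $F$ on $c_1,\dots,c_r$.
Let $u$ be the degree over the circle minus the intersection number with $P_0$. Let $\theta(c_i)$ be the
loop based in $R$ which runs through the tube $V_{c_i}\times[0,1]$.

For a closed orbit $\gamma$ of $h_X$, the number $u(\gamma)$ counts the iterates outside $Q_0$, so it is
non-negative. By (i) and (ii), it vanishes exactly when $\gamma$ has an itinerary $w$ which is a positive
word in the $c_i$. In that case, by (i), $\gamma$ lies in $Q_i$ exactly when it lies in $V_{c_i}$, for
$1\le i\le r$. So $\rho(\gamma)$ is conjugate to $w$, and $\gamma$ is freely homotopic to $\theta(w)$ in
the mapping torus of $h$. Every positive word occurs as such an itinerary.

{\bf Step 3.} {\it The homomorphism $\theta$ is onto.}

Set $J=J_{\delta/2}$. Every crossing of the segment $I=h([-1/2,1/2]\times\{0\})$ with $J$ lies in some
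$H_{c_i}$. The element $\theta(c_i)^{-1}\theta(c_j)$ is the loop of $S$ which follows $I$ from $H_{c_i}$
to $H_{c_j}$ and closes up in $R$. The horizontal segments of first return to $J$ form finitely many
bands, and for large $N$ the segment $I$ runs through all of them. The complement of $J$ and of the cores
of the bands is a union of disks with at most one puncture, because no leaf is closed or joins two
punctures. So the loops through the bands generate $\pi$. The image of $\theta$ thus contains $\pi$ and an
element of degree one. Finally $r\ge2$, because $G(h)$ is not cyclic. \qed

{\bf Proof of Lemma 5.3.} Let $c_1,\dots,c_r$ be the basis of $F$. Label the edges by elements
$\lambda(e)\in F^{(p)}$ which realize $\lambda$. The algebra $\Lambda=\Z_p[[F^{(p)}]]$ of measures on
$F^{(p)}$ is an algebra of non-commutative power series, so it has no zero divisors. The Fox derivatives
$D_i:F^{(p)}\to\Lambda$ satisfy
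\[
y-1=\sum_iD_i(y)(c_i-1)\,,\qquad D_i(yy')=D_i(y)+yD_i(y')\,.
\]

{\bf Claim 1.} {\it There are elements $b_i(v)\in\Lambda$, for the vertices $v$, such that
\[
n_i(e)=D_i(\lambda(e))+b_i(e^-)-\lambda(e)b_i(e^+)
\]
is a finite sum of elements of $F^{(p)}$ for every edge $e$.}

Let $Q$ be a finite quotient of $F^{(p)}$. Let $\Gamma_Q$ be the cover of $\Gamma$ with an edge $(a,e)$
from $(a,e^-)$ to $(a\lambda(e),e^+)$ for each $a\in Q$. Its components are strongly connected and are not
circles. Give $(a,e)$ as weight the coefficient of $1$ in $aD_i(\lambda(e))\in\Z_p[Q]$. Almost every cycle
of $\Gamma_Q$ has a label $y=xwx^{-1}$, where $w$ is a positive word and $y$ is trivial in $Q$. In
$\Z_p[Q]$ we have
\[
D_i(y)=(1-y)D_i(x)+xD_i(w)=xD_i(w)\in\N[Q]\,,
\]
so the weight of the cycle lies in $\N$. Let $\varphi_i$ be given by Lemma 5.2, and set
$b_i(v)=\sum_a\varphi_i(a,v)a^{-1}\in\Z_p[Q]$. Then $n_i(e)\in\N[Q]$.

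The sum of the augmentations of the $n_i(e)$ along a cycle of $\Gamma$ depends neither on the $b_i(v)$ nor
on $Q$. Every edge lies on a cycle, so these augmentations are bounded by a constant $C$ independent of
$Q$. The sums of at most $C$ group elements form a compact subset of $\Lambda$. The claim follows by
compactness.

Set $\nu(v)=1-\sum_ib_i(v)(c_i-1)$. Then
\[
\lambda(e)\nu(e^+)-\nu(e^-)=\sum_in_i(e)(c_i-1)\,.
\]
Let $L$ be the image of $\lambda$, and let $\nu$ be the value of $\nu(v)$ at the base vertex. Then $\nu$
has total mass $1$. For all $y\in L$, the element $(y-1)\nu$ lies in the left ideal $\mathcal J$ generated
by the $c_i-1$ in the abstract group ring $\Z[F^{(p)}]$.

{\bf Claim 2.} {\it The measure $\nu$ has finite support.}

Let $y\in L\setminus\{1\}$, and let $A_y$ be the finite support of $(y-1)\nu$. Let $\Omega$ be a closed
and open set, invariant under left multiplication by $y$ and disjoint from $A_y$. Then
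$(y-1)\,\nu|_\Omega=0$, so $\nu|_\Omega=0$. Hence the support of $\nu$ lies in $\cl y\,A_y$. Now take
$y,y'\in L$ which do not commute. They freely generate a free pro-$p$ group, so $\cl y\cap\cl{y'}=\{1\}$.
Therefore $\cl y\,A_y\cap\cl{y'}\,A_{y'}$ is finite. This proves the claim.

We can thus project $\nu$ to the permutation module $\Z_p[F^{(p)}/F]$. The image is not zero, since its
mass is $1$. It is invariant under $L$, since $\mathcal J$ projects to zero. So $L$ has a finite orbit in
$F^{(p)}/F$, which proves the lemma. \qed

{\bf Proof of Lemma 5.4.} Let $V$ be an open characteristic subgroup of $U$. It is normal in $\bar G$. So
$\omega$ preserves $U$ and $V$, and induces an injective, hence bijective, endomorphism of $U/V$. It
follows that $\omega\in\Aut(U)$.

{\bf Claim.} {\it There exists $y\in U$ such that every automorphism of $U$ which fixes $y$ acts trivially
on $U/V$.}

Let $A=H_1(V,\F_p)$, and let $V_1$ be the kernel of $V\to A$. Since $V$ is free of rank $\ge2$, the module
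$H_1(V_1,\Q_p)$ contains the regular representation of $A$. Its non-trivial isotypic components are
indexed by the hyperplanes of $A$. Give it the norm with unit ball $H_1(V_1,\Z_p)$. Choose $y\in V_1$
whose projections to these components have distinct non-zero norms.

An automorphism $\eta$ of $U$ acts isometrically and permutes the components. If it fixes $y$, it
preserves each component, hence each hyperplane, and so it acts on $A$ as a scalar. Then $v$ and $\eta(v)$
act in the same way on $A$, for all $v\in U$. Now $U/V$ acts faithfully on $A$. Indeed, suppose that a
subgroup $V'/V$ of prime order acts trivially. The five-term exact sequence gives
$\dim A\le\dim H_1(V',\F_p)$, contrary to Schreier's formula. This proves the claim.

Choose $z_V\in\bar G$ with $\omega(y)=z_V(y)$. By the claim, $\omega$ and $z_V$ agree on $U/V$. Since
$\bar G$ is compact, some $z\in\bar G$ agrees with $\omega$ on $U/V$ for all $V$. \qed

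\end{document}
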